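\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\St}{St}

\title{Action rigidity for one-ended hyperbolic Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a one-ended, word-hyperbolic Coxeter group $W$ is abstractly commensurable to every group with which it shares a model geometry, unless $W$ acts geometrically on $\HH^n$ for some $n\ge3$, in which case the conclusion is false. There is no restriction on the dimension, Coxeter matrix or JSJ decomposition of $W$, nor on the second group. The proof recovers from the boundary of $W$ a chamber system which is invariant under all isometries of the model, and uses it to embed a finite-index subgroup of every uniform lattice in a single Dyer group.
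\end{abstract}

\maketitle

\section{Introduction}

A \emph{model geometry} for a group is a proper geodesic metric space on which it acts geometrically, that is, properly and cocompactly by isometries. Groups with a common model geometry are quasi-isometric. So are groups which are \emph{(abstractly) commensurable}, meaning that they have isomorphic subgroups of finite index. In general neither relation implies the other. In this paper we show that for one-ended hyperbolic Coxeter groups a common model geometry forces commensurability, with real hyperbolic space as the only exception.

A \emph{Coxeter group} has finitely many generators $s_i$ and relations $s_i^2=1$ and $(s_is_j)^{m_{ij}}=1$, where $m_{ij}\in\{2,3,\dots,\infty\}$. It is \emph{right-angled} if each $m_{ij}$ is $2$ or $\infty$. Throughout, a hyperbolic group is a word-hyperbolic one. We first describe the results and methods informally. The statements are collected in Section~\ref{sec:statements}.

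Dani, Stark and Thomas~\cite{DST}, extending work of Crisp and Paoluzzi~\cite{CP}, classified two families of two-dimensional right-angled Coxeter groups up to commensurability, as a step towards treating all one-ended hyperbolic ones. They build common covers out of surfaces, and they point out that their arguments depend on the shape of the JSJ graph. For the first family, defined by generalized $\Theta$-graphs, Stark and Woodhouse~\cite{SW} showed that two members are commensurable exactly when they have a common model geometry. Theorems~\ref{thm:main} and~\ref{thm:dyer} give the implication from geometry to commensurability for every one-ended hyperbolic Coxeter group, compared with an arbitrary group. Margolis, Shepherd, Stark and Woodhouse~\cite{MSSW} raise the possibility that symmetric spaces are the only source of failure of this implication among hyperbolic groups. Theorem~\ref{thm:main} confirms this for one-ended Coxeter groups.

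An arbitrary model geometry for $W$ need not resemble the Davis complex. A reflection need not fix a separating subset of it, and its isometries need not preserve the walls of $W$. We therefore work in the boundary $Z$ of $W$, where the fixed set of a reflection does separate. In Section~\ref{sec:reflections} we take the complementary components of these fixed sets, together with all their translates under isometries of the model. When the isometry group is totally disconnected, we show that these \emph{half-spaces} form a locally finite family, and that each has a \emph{twin} with which it can be exchanged while the rest of $Z$ stays fixed.

In Section~\ref{sec:chambers} we construct chambers for this arrangement. There is no interior point from which to start, so we obtain one by maximizing an energy over Patterson--Sullivan measures. Section~\ref{sec:system} shows that the chambers, once labeled, carry a simply transitive action of a Dyer group. Even for right-angled $W$, we must allow walls which cross at other angles, half-spaces with several twins, and pairs of twins nested inside another half-space. Section~\ref{sec:periodic} shows that every uniform lattice virtually preserves a labeling. The proofs are completed in Section~\ref{sec:proofs}, and Section~\ref{sec:discussion} describes the limits of the method.

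Several of our tools are adapted from other settings. Folding of chambers, and the induction in Lemma~\ref{lem:tits}, are due to Tits~\cite{Tits}; see also~\cite{Davis}. Reflections with separating fixed sets in manifolds are treated in~\cite{AKLM}. The rearrangement in Section~\ref{sec:measure} is the two-point symmetrization of Baernstein and Taylor~\cite{BT}. The expansion in Lemma~\ref{lem:triangular} is modeled on the decomposition by descent sets in~\cite{Davis}. The idea of removing holonomy along ``e-walls'' by means of separability is Haglund's~\cite{Haglund}.

The closest earlier theorems concern lattices acting on one specified complex, beginning with Leighton's theorem for trees~\cite{Leighton}. Haglund~\cite{Haglund} treated hyperbolic right-angled buildings and the Davis complexes of two-dimensional hyperbolic Coxeter groups, under a separability hypothesis which now follows from Agol's theorem~\cite{Agol}. Under similar hypotheses, Shepherd~\cite{Shepherd} treated all right-angled buildings associated to graph products of finite groups, and Woodhouse~\cite{Woodhouse} treated Davis complexes defined by Kneser complexes. These results give commensurability after conjugation in the automorphism group of the complex. We obtain abstract commensurability, but for all models.

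\subsection{Definitions and statements of results}\label{sec:statements}

\begin{definition}[Action rigidity]
A group is \emph{action rigid} if it is commensurable to every group with which it has a common model geometry.
\end{definition}

This is slightly stronger than the notion in~\cite{MSSW}, which allows finite kernels.

\begin{thm}\label{thm:main}
A one-ended hyperbolic Coxeter group is action rigid if and only if it does not act geometrically on $\HH^n$ for any $n\ge3$.
\end{thm}

\begin{definition}[Dyer group]
Let $S$ be a finite set, with integers $q_i\ge2$ for $i\in S$ and $m_{ij}=m_{ji}\in\{2,3,\dots,\infty\}$ for $i\ne j$. Suppose $q_i=q_j=2$ whenever $3\le m_{ij}<\infty$. The associated \emph{Dyer group} has generators $a_i$, relations $a_i^{q_i}=1$ and, when $m_{ij}<\infty$, the relation $a_ia_ja_i\cdots=a_ja_ia_j\cdots$ with $m_{ij}$ letters on each side.
\end{definition}

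We call a group a \emph{uniform lattice} of a locally compact group if it maps with finite kernel onto a discrete cocompact subgroup.

\begin{thm}\label{thm:dyer}
Let $W$ be a one-ended hyperbolic Coxeter group which is a uniform lattice of a totally disconnected locally compact group $G_0$. There is a Dyer group $\Delta$ such that every uniform lattice of $G_0$ is commensurable to $\Delta$.
\end{thm}

In particular, there are no exceptions when the model is a graph.

\begin{cor}\label{cor:graph}
If a one-ended hyperbolic Coxeter group acts geometrically on a connected, locally finite graph, then all groups acting geometrically on that graph are commensurable.
\end{cor}

A group of quasi-isometries is \emph{uniform} if, for some $K$, each of its elements is at bounded distance from a $(K,K)$-quasi-isometry.

\begin{cor}\label{cor:uniform}
Let $W$ be a one-ended hyperbolic Coxeter group which does not act geometrically on any $\HH^n$.
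\begin{enumerate}
\item If the quasi-isometry group of $W$ is uniform, then every finitely generated group quasi-isometric to $W$ is commensurable to $W$.
\item If the abstract commensurator of $W$ is uniform, then there is a connected, locally finite graph $X$ such that a group is commensurable to $W$ if and only if it acts geometrically on~$X$.
\end{enumerate}
\end{cor}

For groups whose boundary has no cut pair, the hypothesis of (2) is Conjecture~1.1 of Lazarovich, Krishna and Mj~\cite{LKM}, who prove an averaged form of it. A resolution of that conjecture has been reported, but nothing below relies on it.

\section{Preliminaries}

We record facts about boundaries in Section~\ref{sec:boundary}, about Dyer groups in Section~\ref{sec:dyer}, and about separability in Section~\ref{sec:sep}.

\subsection{The boundary of a Coxeter group}\label{sec:boundary}

From now on $W$ is a one-ended hyperbolic Coxeter group, and $Z$ is its boundary with a visual metric. The space $Z$ is connected, locally connected and without cut points~\cite{BM,Swarup}.

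A reflection $r$ of $W$ divides the Cayley graph into the convex sets $H_r^+=\{w:|rw|>|w|\}$ and $H_r^-=rH_r^+$. Let $Z_r^\pm$ be the set of points of $Z$ which are not limits of $H_r^\mp$. These \emph{roots} are disjoint open sets exchanged by $r$, and the rest of $Z$ is the fixed set $\Fix(r)$. We ignore reflections whose roots are empty. For the others, $\Fix(r)$ is the limit set of a quasiconvex subgroup of infinite index, namely the centralizer of $r$.

For $A\subset Z$ with at least two points, the \emph{depth} $\dep A\in\frac12\mathbb N$ is the least Gromov product of two points of $A$. Thus depth is large exactly when diameter is small. We use four facts.
\begin{enumerate}[(W1)]
\item For each $\eps>0$, the set $Z\setminus Z_r^+$ has diameter less than $\eps$ for all but finitely many $r$.
\item Each point of $Z$ lies in infinitely many roots $Z_r^-$.
\item If $A\subset Z_r^-$, then $\dep(rA)\le\dep A-1$.
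\item For reflections $r$ and $u$, there is a choice of sign such that $r(Z_u^+\cap Z_r^\pm)\subset Z_u^+$.
\end{enumerate}
Here (W1) follows from convexity, and (W3) from the definition of $H_r^-$. For (W2), a geodesic ray crosses infinitely many walls and stays near only finitely many. For (W4), in the geometric representation $r$ changes a root by a multiple of the root of $r$.

\subsection{Dyer groups}\label{sec:dyer}

Let $\Delta$ be a Dyer group, with length measured using all powers of the $a_i$ as generators. We recall the following from~\cite{Dyer,PS}. For $T\subset S$, the subgroup $\Delta_T=\langle a_i:i\in T\rangle$ is the Dyer group on $T$, and is convex. Each coset of $\Delta_T$ has a unique shortest element $w$, and $|wv|=|w|+|v|$ for $v\in\Delta_T$. We call $i$ a \emph{descent} of $w$ if $w$ is not shortest in $w\langle a_i\rangle$, and write $I(w)$ for the set of descents. Then $w$ is shortest in $w\Delta_T$ exactly when $I(w)\cap T=\emptyset$, and $m_{ij}<\infty$ for $i,j\in I(w)$.

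Let $N$ be a finite group with normal subgroups $N_i$ for $i\in S$. Put $N_I=\bigcap_{i\in I}N_i$, with $N_\emptyset=N$. Let $\cG$ be the group of functions $\Delta\to N$ which, for each $i$, are constant modulo $N_i$ on every coset $w\langle a_i\rangle$. For $b\in N_{I(w)}$, let $[b]_w$ be the function equal to $b$ on $w\Delta_{S\setminus I(w)}$ and to $1$ elsewhere. It lies in $\cG$. Order $\Delta$ by nondecreasing length.

\begin{lemma}\label{lem:triangular}
Every $\alpha\in\cG$ is uniquely a product $\prod_w[b_w]_w$ with $b_w\in N_{I(w)}$. If $\alpha$ takes values in a subgroup of $N$, then all $b_w$ lie in that subgroup. A function on a ball about $1$ which satisfies the conditions defining $\cG$ there extends to an element of $\cG$.
\end{lemma}

\begin{proof}
Suppose $\alpha$ is trivial on all elements before $w$. Then $\alpha(w)\in N_i$ for every descent $i$. Dividing by $[\alpha(w)]_w$ makes $\alpha$ trivial at $w$ and changes no earlier value. All assertions follow by induction.
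\end{proof}

\subsection{Separability}\label{sec:sep}

Let $\Lambda$ be a hyperbolic group acting geometrically on a CAT(0) cube complex. Then $\Lambda$ is virtually compact special~\cite{Agol}. Hence it is virtually torsion-free, and its quasiconvex subgroups are separable and virtually compact special~\cite{HW}. Such groups are good in the sense of Serre~\cite{MZ}: each cohomology class of positive degree with finite coefficients vanishes on some finite-index subgroup.

Call an $H$-module $M$ \emph{virtually acyclic} if $\varinjlim H^k(H';M)=0$ for all $k\ge1$, where the limit is over finite-index subgroups $H'\le H$.

\begin{lemma}\label{lem:sep}
Let $H\le\Lambda$ act on a set $\cR$ with finitely many orbits and with stabilizers $H_Q$ quasiconvex in $\Lambda$.
\begin{enumerate}
\item Let $\mathcal P\to\cR$ be $H$-equivariant, and suppose the fiber over each $Q$ contains a finite $H_Q$-orbit. Then there is a section equivariant under a finite-index subgroup.
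\item Given an $H$-invariant, locally finite simplicial graph on $\cR$, some finite-index subgroup has no two adjacent vertices in the same orbit.
\item For a finite abelian group $A$, the module $A^{\cR}$ is virtually acyclic.
\end{enumerate}
\end{lemma}

\begin{proof}
Given finite-index subgroups $L_Q\le H_Q$ for orbit representatives $Q$, separability provides a finite-index normal subgroup $H'\le H$ with $H'\cap H_Q\le L_Q$. For (1), let $L_Q$ fix a point of the fiber. By normality, every $H'$-stabilizer then fixes a point of the corresponding fiber, and we choose such points orbit by orbit. For (3), Shapiro's lemma identifies $H^k(H';A^\cR)$ with the product of the groups $H^k(H'_Q;A)$ over the $H'$-orbits, and goodness supplies subgroups $L_Q$ killing a given class. For (2), separate each $H_Q$ from the finitely many cosets which carry $Q$ to a neighbor, and take a normal core.
\end{proof}

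\section{Reflections of the boundary}\label{sec:reflections}

We study reflections of $Z$ in Section~\ref{sec:two}, construct the family of half-spaces in Section~\ref{sec:halfspaces}, and determine their relative positions in Section~\ref{sec:twins}.

\subsection{Components of reflections}\label{sec:two}

A \emph{reflection of $Z$} is a homeomorphism $r$ of order two which preserves no component of $Z\setminus\Fix(r)$. We call these the \emph{components of $r$}. They are open, and their boundaries are fixed by $r$. Reflections of $W$ are examples.

\begin{lemma}\label{lem:normal}
Let $C$ be a component of a reflection $r$, and let $N$ be a group of homeomorphisms normalized by $r$. If $P=\bigcap_{a\in N}aC$ is open and nonempty, then $N$ preserves $C$.
\end{lemma}

\begin{proof}
If $P\ne C$, there is a point $z\in C\cap\partial P$, since $C$ is connected. Then $z\in\partial(aC)$ for some $a\in N$, so $z$ is fixed by $t=ara^{-1}$. As $t\in rN$, we have $tP=rP\subset rC$. Thus $z\in\overline{rC}$, which is disjoint from $C$. Hence $P=C$.
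\end{proof}

\begin{lemma}\label{lem:lox}
Let $r$ and $s$ be reflections such that $g=sr$ has north--south dynamics. Then $Z=C\cup D$ for some components $C$ of $r$ and $D$ of $s$.
\end{lemma}

\begin{proof}
The reflections $t_k=g^kr$ invert $g$, so they exchange its attracting and repelling points $\xi^+$ and $\xi^-$. Let $C_k\ni\xi^+$ and $C_k'\ni\xi^-$ be components of $t_k$. Then $gC_k=C_{k+2}$ and $t_kC_l=C'_{2k-l}$.

Fix $n$ and put $P=\bigcap_{l\le n}C_l$. As $l\to-\infty$ the sets $Z\setminus C_l$ shrink to $\xi^-\notin\overline{C_n}$. So $P$ is a finite intersection, and is an open neighborhood of $\xi^+$. If $P\ne C_n$, some $z\in C_n\cap\partial P$ lies in $\partial C_k$ with $k<n$. Then $z=t_kz$ lies in the closure of $t_kP=\bigcap_{l\ge2k-n}C'_l\subset C_n'$, which is absurd.

Thus the $C_k$ decrease and the $C_k'=rC_{-k}$ increase. No point is fixed by both $r$ and $s$, so $\partial C_0=\partial C_0'\subset C_1'$ and $\partial C_1'=\partial C_1\subset C_0$. Hence $C_0\cup C_1'$ is open and closed.
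\end{proof}

\begin{lemma}\label{lem:ell}
Let $C$ and $D$ be components of reflections $r$ and $s$ respectively, both with finite $\langle r,s\rangle$-orbit. Suppose $x\in D$ is fixed by $r$, and $sx\notin rC$. Then $r(D\cap C)\subset D$ and $r(sD\cap rC)\subset sD$.
\end{lemma}

\begin{proof}
For $z\in Z$, let $v(z)$ be the set of members of the two orbits which contain $z$. Form a finite graph with vertices $v(z)$, joining $v$ to $v'$ if a point of type $v$ is a limit of points of type $v'$. The group $\langle r,s\rangle$ acts on this graph.

Let $(E,t)$ be $(C,r)$ or $(D,s)$, and put $\hat E=v(E)$. The set $\hat E$ is connected because $E$ is. A neighbor of $\hat E$ outside $\hat E$ is the type of a point of $\partial E$, so it is fixed by $t$.

Let $M$ be the adjacency matrix and put $g=(1-\eps M)^{-1}$ for a small $\eps>0$. For a vertex $p$, the function $u_p^t=g(p,\cdot)-g(tp,\cdot)$ vanishes at vertices fixed by $t$, and solves $(1-\eps M)u=\delta_p-\delta_{tp}$. Solving this equation on $\hat E$ with zero boundary values shows that $u_p^t$ is positive on $\hat E$ if $p\in\hat E$, negative on $\hat E$ if $p\in t\hat E$, and zero on $\hat E$ otherwise. If $p\in\hat E$, then by uniqueness $u_p^t$ also vanishes outside $\hat E\cup t\hat E$.

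Now take $p=v(x)$ and $u=u_p^s$, so that $\hat D=\{u>0\}$ and $s\hat D=\{u<0\}$. Since $rp=p$, we have $u(rq)-u(q)=u^r_{sp}(q)\ge0$ for $q\in\hat C$. Both inclusions follow.
\end{proof}

A family of subsets of $Z$ is \emph{locally finite} if, for each $\eps>0$, it has only finitely many members $C$ such that both $C$ and $Z\setminus C$ have diameter at least $\eps$.

\begin{lemma}\label{lem:null}
The components of the reflections of $W$ form a locally finite family.
\end{lemma}

\begin{proof}
By (W1) and (W2), for all but finitely many $r$ there is a root $Z_t^-\supset Z\setminus Z_r^+$ of diameter less than $\eps$. Then $rt$ maps $Z_t^-$ properly into itself, so it has infinite order. Lemma~\ref{lem:lox} gives components $C$ of $r$ and $D$ of $t$ with $C\cup D=Z$. Since $D\supset\Fix(r)$, we have $D\subset Z_t^-$. Thus $Z\setminus C$, which contains all other components of $r$, has diameter less than $\eps$.

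It remains to show that a fixed $r$ has finitely many components of diameter at least $\eps$. We may assume all roots $Z_u^+$ have diameter at least $\eps$. Cover $Z$ by finitely many roots $Z_u^-$ such that $Z_u^-$ and $rZ_u^-$ have diameter less than $\eps$, and let $\delta$ be a Lebesgue number. The compact set of points which $r$ moves by at least $\delta/2$ meets finitely many components. Let $C$ be any other component of diameter at least $\eps$, and let $A\subset C$ be a root of least depth. We claim that $A\cup rA$ has diameter at least $\delta$. This bounds the diameter of $A$ from below. By (W1), infinitely many such roots cannot be disjoint, so the claim finishes the proof.

Suppose instead that $A\cup rA\subset Z_u^-$, and put $u'=rur$. Then $A\subset Z_u^-\cap Z_{u'}^-$. If $ru$ had infinite order, Lemma~\ref{lem:lox} would place $C$ or $rC$ in a component of $u$, hence in $Z_u^-$, and $C$ would be too small. So $ru$ has finite order. As $C$ is connected and lies in neither $Z_u^-$ nor $Z_{u'}^-$, it contains points $x\in\Fix(u)$ and $x'\in\Fix(u')$. By (W3), neither $uA$ nor $u'A$ lies in $C$. Lemma~\ref{lem:ell} therefore gives $rx\in Z_u^+$ and $rx'\in Z_{u'}^+=rZ_u^+$. So $Z_u^+$ contains $rx$ and $x'$, which lie in different roots of $r$, but contains neither $x$ nor $rx'$. This contradicts (W4).
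\end{proof}

\subsection{Half-spaces}\label{sec:halfspaces}

Fix $G_0$ as in Theorem~\ref{thm:dyer}. It acts continuously on $Z$, which is the boundary of its Cayley--Abels graph. A \emph{half-space} is a $G_0$-translate of a component of a reflection of $W$. The set $\cC$ of half-spaces is a basis for the topology, by (W1) and (W2).

Let $C$ be a component of a reflection $r$ of $W$. For a small compact open subgroup $U$, the group $N=U\cap rUr$ has an orbit inside $C$, so it preserves $C$ by Lemma~\ref{lem:normal}. Thus half-spaces have open stabilizers. Write $G_0=KW$ with $K$ compact. Since $K$ is equicontinuous and carries each half-space to finitely many others, Lemma~\ref{lem:null} shows that $\cC$ is locally finite.

Let $G$ be the group of all homeomorphisms of $Z$ which preserve $\cC$. A \emph{side} is a half-space or the complement of one. A subset $x\subset\cC$ \emph{chooses} the sides $C$ for $C\in x$ and $Z\setminus C$ for $C\notin x$. It is \emph{bounded} if the diameters of the sides it chooses are bounded below. The distance $d(x,x')=|x\triangle x'|$ between bounded sets is finite. Let $V$ consist of the bounded sets whose chosen sides meet pairwise. Equivalently, whenever two sides cover $Z$, one of them is chosen.

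\begin{prop}\label{prop:cube}
The set $V$ is the vertex set of a locally finite CAT(0) cube complex with one hyperplane for each half-space. Every uniform lattice of $G_0$ acts on it geometrically. Its Gromov boundary is $G$-equivariantly $Z$, and vertices converging to $z$ eventually choose each side with $z$ in its interior.
\end{prop}

\begin{proof}
For distinct $z_1,z_2,z_3$, the set $m(z_1,z_2,z_3)$ of half-spaces containing at least two of the $z_i$ lies in $V$. Every side has interior, so it is chosen by such a vertex. Sageev's construction~\cite{Sageev} now gives the cube complex. A sufficiently small side lies in a larger half-space not chosen by a given $x\in V$, so $x$ has no neighbor across it. Hence the complex is locally finite.

Let $\dep x$ be the greatest depth of a side chosen by $x$. Only finitely many vertices have depth below a given bound. Fix a finite cover of $Z$ by roots $Z_u^-$, with Lebesgue number $3\delta$. The sides of diameter less than $\delta$ chosen by $x$ all lie in one $Z_u^-$. By (W3), $\dep(ux)\le\max(\dep x-1,L)$ for a constant $L$. So $W$ acts cocompactly.

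The map $m$ is $G$-equivariant and takes compact sets of distinct triples to finite sets. Preimages of finite sets are relatively compact, since $m(z_1,z_2,z_3)$ contains a small half-space when two of the $z_i$ are close. Uniform lattices act properly and cocompactly on triples, hence on $V$, and $m$ identifies the boundaries. Finally, vertices converging to $z$ stay close to vertices $m(z_1,z_2,z_3)$ with $z_1,z_2\to z$, and $z$ lies in arbitrarily long chains of small half-spaces.
\end{proof}

Automorphisms of this complex are semisimple~\cite{Bridson}. So each element of $G$ either has finite orbits on $\cC$ or has north--south dynamics on $Z$.

\subsection{Swaps and twins}\label{sec:twins}

A \emph{swap} of disjoint half-spaces $C$ and $C'$ is an involution in $G$ which exchanges them and fixes every other point. If a swap exists, $C$ and $C'$ are \emph{twins}.

\begin{lemma}\label{lem:swap}
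If $C\in\cC$ is a component of a reflection $r\in G_0$, then the map $\sigma$ equal to $r$ on $C\cup rC$ and to the identity elsewhere is a swap. In particular, every half-space has a twin.
\end{lemma}

\begin{proof}
The map $\sigma$ is a homeomorphism. We show that $\sigma D\in\{D,rD\}$ for each $D\in\cC$. This is clear if $D$ lies in a component of $r$. Otherwise $D$ meets $\Fix(r)$, and Lemma~\ref{lem:lox} or Lemma~\ref{lem:ell} shows that $D\triangle rD\subset C_1\cup rC_1$ for a single component $C_1$ of $r$. The conclusion follows.
\end{proof}

Twins have the same boundary and are components of its complement. Conjugating one swap by another shows that twins fall into equivalence \emph{classes}. We write $\bC$ for the class of $C$, $|\bC|$ for the union of its members, and $\partial\bC$ for their common boundary. Classes are finite, since $\partial\bC$ has at least two points and $\cC$ is locally finite. A pair of twins may have many swaps.

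Given a swap $r$ of $C$ and $C'$, we say a set $D$ \emph{leans to} $C$ if $r(D\cap C')\subset D$, or equivalently if $rD\subset D\cup C'$. In that case $rD$ and $Z\setminus D$ lean to $C'$.

\begin{lemma}\label{lem:lean}
Let $r$ swap $C$ and $C'$, and let $s$ swap $D$ and $D'$.
\begin{enumerate}
\item If $r$ fixes $x\in D$ and $sx\notin C$, then $D$ leans to $C$ and $D'$ leans to $C'$.
\item If $r$ fixes both $x\in D$ and $sx$, then $r$ preserves $D$ and $D'$.
\item The half-space $D$ leans to $C$ or to $C'$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $sr$ has finite orbits on $\cC$, then (1) is Lemma~\ref{lem:ell}. Otherwise Lemma~\ref{lem:lox} and the hypotheses force $C'\cup D=Z$, which gives (1). Part (2) follows. So does (3), unless $D$ misses $\Fix(r)$, in which case $D$ lies in $C$ or $C'$.
\end{proof}

\begin{lemma}\label{lem:position}
Two distinct classes $\bC$ and $\bD$ are in exactly one of the following positions.
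\begin{enumerate}
\item \emph{Disjoint:} $|\bC|\cap|\bD|=\emptyset$.
\item \emph{Nested:} $|\bD|\subset C$ for some $C\in\bC$, written $\bD\prec\bC$, or the reverse.
\item \emph{Facing:} $C\cup D=Z$ for some $C\in\bC$ and $D\in\bD$.
\item \emph{Orthogonal:} each member of either class meets the boundary of the other class, and is preserved by its swaps.
\item \emph{Oblique:} both classes have two members, each member of either class meets the boundary of the other, and no swap of either class preserves the other class.
\end{enumerate}
In case (5), if $D$ leans to $C$ then the twin of $D$ leans to the twin of $C$.
\end{lemma}

\begin{proof}
Suppose $\partial\bC$ misses $|\bD|$. Each $D\in\bD$ then misses $|\bC|$ or lies in some $C\in\bC$. In the latter case $\partial\bD$ meets $C$, so all of $|\bD|$ lies in $C$. This gives (1) or (2).

So assume each boundary meets the union of the other class, and that (3) fails. By Lemma~\ref{lem:lox}, a swap of $\bC$ and a swap of $\bD$ generate a group with finite orbits on $\cC$. Take $x\in\partial\bC\cap D$ with $D\in\bD$, take $y\in\partial\bD\cap|\bC|$, and let $s$ be a swap of $\bD$ moving $x$.

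If $sx\notin|\bC|$, then every swap $r$ of $\bC$ preserves $D$ by Lemma~\ref{lem:lean}(2), so $ry\in\partial\bD$. The same lemma, applied to $y$ and $ry$, shows that swaps of $\bD$ preserve every member of $\bC$. Repeating with the roles exchanged gives (4).

Otherwise, every swap of either class which moves a boundary point of the other class moves it into the union of that class. Say $sx\in C_1\in\bC$. Suppose some $C_2\in\bC$ misses $\partial\bD$. It accumulates at $x$, so $C_2\subsetneq D$. Then $sD$ misses $\partial\bC$, so $sD\subset C_1$. A swap $r$ of $C_1$ and $C_2$ now satisfies $rsD\subsetneq D$, contradicting finiteness of orbits. So every member of $\bC$ meets $\partial\bD$. If $\bC$ had two members besides $C_1$, a swap of these would fix $x$ and $sx$. It would thus preserve $\partial\bD$ while moving one of its points, which we have excluded. By symmetry (5) holds. The last assertion follows from Lemma~\ref{lem:lean}(1), since $D$ does not lean both ways.
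\end{proof}

\begin{lemma}\label{lem:nested}
Suppose $|\bC|\subset E$ for a half-space $E$. If $\bD$ is oblique to $\bC$, then either $|\bD|\subset E$, or $D\cup E=Z$ for some $D\in\bD$. Consequently, if a class is neither nested in $\bE$ nor facing $\bE$, then swaps of $\bC$ preserve each of its members.
\end{lemma}

\begin{proof}
Since $\partial\bD$ meets $E$, the only other possibility is that $\bD$ is orthogonal or oblique to $\bE$. Then $\partial\bD$ meets a twin $E'$ of $E$. If $s$ swaps $\bD$, there is a point $x\in|\bD|$ with $x,sx\in E'$. By Lemma~\ref{lem:lean}(2), swaps of $\bC$ preserve $\bD$, a contradiction. For the last sentence, such a class is not oblique to, facing, equal to or nested in $\bC$.
\end{proof}

\begin{lemma}\label{lem:distant}
For each $\eps>0$, every sufficiently small subset of $Z$ lies in a half-space having a twin whose complement has diameter less than $\eps$.
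\end{lemma}

\begin{proof}
Choose three points lying on the boundary of no half-space, and let $U\le G$ be the stabilizer of their image under $m$. The group $U$ is equicontinuous. Since $m$ is constant near this triple, $U$ contains every element of $G$ with small enough support.

By the first paragraph of the proof of Lemma~\ref{lem:null}, we can cover $Z$ by finitely many roots $Z_t^-$ with the following property. For each component $E\subset Z_t^-$ of $t$, either the swap of $E$ and $tE$ from Lemma~\ref{lem:swap} lies in $U$, or every $U$-translate of $Z\setminus tE$ has diameter less than $\eps$.

Each point has a connected neighborhood $A$ all of whose $U$-translates lie in members of this cover. Choose $g\in U$ minimizing $\dep(gA)$, and let $gA\subset E\subset Z_t^-$. By (W3), the swap of $E$ and $tE$ is not in $U$. So $g^{-1}E\supset A$ has a twin as required. Now take a Lebesgue number.
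\end{proof}

\section{Construction of chambers}\label{sec:chambers}

A chamber will be a consistent selection of twins. We first construct a measure which has a definite preference between any two twins, and then use it to make the selection.

\subsection{A polarized measure}\label{sec:measure}

A finite measure $\mu$ on $Z$ is \emph{polarized} if, for every swap $r$, one of its two half-spaces $C$ satisfies $\mu(A)\ge\mu(rA)$ for all Borel sets $A\subset C$. Point masses are polarized.

\begin{prop}\label{prop:measure}
There are a vertex $x\in V$ and a polarized measure $\nu$ such that $\nu(C)>\nu(C')$ whenever $C\in x$ and $C'$ is a twin of $C$.
\end{prop}

\begin{proof}
Let $h$ be the exponential growth rate of $V$, and fix $x_0\in V$. For a bounded set $x$, let $\nu_x$ be the weak limit of
\[
\sum_{y\in V}e^{-s\,d(x,y)}\delta_y\Big/\sum_{y\in V}e^{-s\,d(x_0,y)}
\]
along a fixed suitable sequence $s\downarrow h$. Then $g\nu_x=\nu_{gx}$ for $g\in G$. Let $(z|w)_x$ be the number of sides which contain $z$ and $w$ and are not chosen by $x$. Up to a bounded error, this is the Gromov product.

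We use the standard properties of Patterson--Sullivan measures~\cite{Coornaert}. The support of $\nu_x$ is $Z$, and $\nu_x\{w:(z|w)_x\ge n\}=O(e^{-hn})$. Limit sets of infinite-index quasiconvex subgroups are porous, hence null, so every $\partial\bC$ is null. Regard a point $z$ as the set of half-spaces containing it. For bounded $x$ and $y$, the difference $b_{x,y}(z)=d(x,z)-d(y,z)$ makes sense as a finite sum, and $\nu_x=e^{-hb_{x,y}}\nu_y$.

Fix $0<\beta<h$. The energy
\[
\mathcal E(x)=\iint e^{\beta(z|w)_x}\,d\nu_x(z)\,d\nu_x(w)
\]
is finite and $G$-invariant. Choose $x\in V$ maximizing it.

Let $r$ swap $C$ and $C'$. Consider the finitely many pairs $\{D,rD\}$ with exactly one member in $x$, named so that $D$ leans to $C$. Call the pair \emph{good} if $D\in x$, and \emph{bad} otherwise. We show that good and bad pairs do not both occur.

Let $x^+$ be obtained from $x$ by replacing $rD$ by $D$ in each bad pair. Thus $x^+$ chooses a side $A$ leaning to $C$ if $x$ chooses $A$ or $rA$, and chooses a side $A$ leaning to $C'$ if $x$ chooses both. To see that $x^+\in V$, suppose $A_1\cup A_2=Z$. If $A_1$ leans to $C$ and is not chosen by $x^+$, then $x$ chooses $A_2$ and $rA_2$, so $x^+$ chooses $A_2$. If both $A_i$ lean to $C'$, then also $A_1\cup rA_2=Z=rA_1\cup A_2$, and the same conclusion holds.

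The bounded set $y=x\cap rx$ is $r$-invariant. Put $\gamma=h-\beta/2$ and $K(z,w)=e^{\beta(z|w)_y}$. Then
\[
\mathcal E(x)=Q(f):=\iint K(z,w)f(z)f(w)\,d\nu_y(z)\,d\nu_y(w),\qquad f=e^{-\gamma b_{x,y}},
\]
and likewise for $x^+$. For $z,w\in C$, the difference $(z|w)_y-(z|rw)_y$ counts the pairs with $z,w\in D\setminus rD$. One such pair is $\{C,C'\}$, so $K(z,w)>K(z,rw)$. If $f_e$ and $f_o$ are the even and odd parts of $f$ under $r$, then
\[
Q(f)=Q(f_e)+2\iint_{C\times C}\big(K(z,w)-K(z,rw)\big)f_o(z)f_o(w)\,d\nu_y(z)\,d\nu_y(w).
\]
For $z\in C$, let $l(z)$ and $k(z)$ count the good and bad pairs with $z\in D\setminus rD$. On $C$ we have $f_e=f_0\cosh\gamma(l-k)$ and $f_o=f_0\sinh\gamma(l-k)$ for some positive function $f_0$. Passing to $x^+$ replaces $l-k$ by $l+k$, and changes neither $f_0$ nor the values of $f$ on $\Fix(r)$. So neither integrand decreases, and the second increases wherever $l(z)>0$ and $k(w)>0$. Each set $D\setminus rD$ has interior, since if $D$ meets $\partial(rD)$ then it meets a twin of $rD$. If both kinds of pair occurred, we would therefore have $\mathcal E(x^+)>\mathcal E(x)$.

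Hence $l-k$ does not change sign, and $\nu=\nu_x$ is polarized. If $C\in x$, then $\{C,C'\}$ is good, so $l-k\ge1$ on $C$.
\end{proof}

\subsection{Chambers}

\begin{definition}
A \emph{chamber} is a bounded set $c\subset\cC$ containing at most one member of each class, such that:
\begin{enumerate}[(C1)]
\item if $C\cup D=Z$, then $C\in c$ or $D\in c$;
\item if $D\in c$ and $D\subset C$, then $C\in c$;
\item if $r$ swaps $C$ and $C'$, and $D$ leans to $C$, and $rD\in c$, then $D\in c$ or $C'\in c$; and
\item if no member of $\bD$ lies in $c$, then $|\bD|\subset E$ for some $E\notin c$ having a twin in $c$.
\end{enumerate}
We write $\Omega$ for the set of chambers.
\end{definition}

\begin{prop}
Chambers exist.
\end{prop}

\begin{proof}
Take $x$ and $\nu$ from Proposition~\ref{prop:measure}, and a dense sequence $(z_n)$ in $Z$. In each class, call \emph{first} the member for which the sequence of masses under $\nu,\delta_{z_1},\delta_{z_2},\dots$ is lexicographically largest. Call a class \emph{buried} if it is nested in a half-space which is not first. Let $c$ consist of the first members of the classes which are not buried.

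Members of $x$ are first, and $x$ is closed under enlarging half-spaces. Hence $x\subset c$, which gives (C1). For (C2), let $D\in c$ and $D\subsetneq C$. By Lemma~\ref{lem:position}, either $|\bD|\subset C$, in which case $C$ is first and not buried, or $D'\cup C=Z$ for a twin $D'\notin c$ of $D$, in which case (C1) applies. By Lemma~\ref{lem:distant}, a small half-space lies in one having a twin in $x$. So $c$ is bounded, by (C2). For (C4), take a largest half-space which buries $\bD$. One exists by local finiteness, since such half-spaces are not in $x$.

For (C3), assume $rD\in c$, $C'\notin c$ and $rD\ne D$. If $D\subset C$ then $rD\subset C'$, contradicting (C2). If $D\cup C'=Z$ then $D\in c$. By Lemma~\ref{lem:position}, the only other case is that $\bC$ and $\bD$ are oblique.

If $\bC$ is buried in $E$, then Lemma~\ref{lem:nested} and (C1) give $rD\cup E=Z$. Hence $D\cup E=Z$ and $D\in c$. So assume $\bC$ is not buried, whence $C\in c$. If $\bD$ were buried in $E$, we would similarly get $C\cup E=Z$. Then $rD\subset D\cup C'\subset E$, contradicting (C2). It remains to show that $D$ is first.

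Let $D'$ be the twin of $D$, and let $s$ swap them. Let $\mu$ be the earliest measure in our list which distinguishes the members of at least one of $\bC$, $\bD$ and $r\bD$. Since $C$ and $rD$ are first, $\mu$ is polarized, and $D'$ leans to $C'$,
\[
\mu(D)\ge\mu(rD)\ge\mu(rD')\ge\mu(D').
\]
Suppose equality holds throughout. Then $\mu$ is invariant under $s$ and $rsr$, so $\mu-r\mu$ is invariant under $N=\langle(rs)^2\rangle$. Its positive part is carried by $C$, hence by $\bigcap_{a\in N}aC$. Now $N$ does not preserve $C$: otherwise $r$ would exchange $sC$ and $sC'$, so $sC$ would lie in $C$ or $C'$, and finiteness of orbits would give $s\bC=\bC$. By Lemma~\ref{lem:normal} the intersection is empty. Thus $r\mu=\mu$, contrary to the choice of $\mu$. Hence $\mu(D)>\mu(D')$.
\end{proof}

Two chambers are \emph{opposite} on a class if they contain different members of it.

\begin{lemma}\label{lem:basic}
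Let $c,c'\in\Omega$, and let $r$ swap $C$ and $C'$.
\begin{enumerate}
\item Each class on which $c$ and $c'$ differ equals, or is nested in, one on which they are opposite.
\item If $c$ contains neither $C$ nor $C'$, then $rc=c$.
\item If $C\in c\cap c'$, then $d(c,c')<d(c,rc')$. If $C\in c$, then $C=\{z:b_{c,rc}(z)<0\}$.
\item The group $G$ is transitive on $\Omega$. Balls in $\Omega$ are finite, and every uniform lattice of $G_0$ acts on $\Omega$ with finite stabilizers and finitely many orbits.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from (C4) and (C2), and (2) from (C3). For (3), let $D$ lean to $C$. If a chamber containing $C$, or a point of $C$, selects exactly one of $D$ and $rD$, then it selects $D$. So each pair $\{D,rD\}$ contributes with the asserted sign, and $\{C,C'\}$ contributes strictly.

By (1) and (3), swaps move any chamber to any other. So each chamber $gc$ is at bounded distance from the vertex $gx$. Vertex stabilizers have finite orbits on $\cC$, so each vertex arises in this way from finitely many chambers. Now apply Proposition~\ref{prop:cube}.
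\end{proof}

\section{The chamber system}\label{sec:system}

We define walls and panels in Section~\ref{sec:walls}, label the walls in Section~\ref{sec:labels}, and obtain the action of a Dyer group in Section~\ref{sec:action}.

\subsection{Walls and panels}\label{sec:walls}

A set $\cL$ of classes is \emph{closed} if it contains all classes nested in its members and is invariant under the swaps of its members. An example is $\{\bD:\bD\preceq\bC\}$.

\begin{lemma}\label{lem:common}
Suppose $c$ and $c'$ agree outside a closed set $\cL$, and $r$ swaps $C\in c$ with $C'\in c'$. Then the part of $c$ outside $\cL$ is $r$-invariant.
\end{lemma}

\begin{proof}
Let $D$ lean to $C$, with $\bD\notin\cL$. By (C3), $rD\in c$ implies $D\in c$, and $D\in c'$ implies $rD\in c'$.
\end{proof}

A half-space $C\in c$ is a \emph{wall} of $c$ if some chamber is opposite to $c$ on $\bC$ and on no other class. The corresponding \emph{panel} is the set of chambers which agree with $c$ outside $\{\bD:\bD\preceq\bC\}$. By Lemmas~\ref{lem:basic} and~\ref{lem:common}, every swap of $\bC$ preserves the panel. To \emph{cross} the wall is to apply to $c$ a swap of $C$ with one of its twins. By (C2), the result is opposite to $c$ only on $\bC$. Every chamber of the panel contains a member of $\bC$, by (C4), and this member is therefore a wall of it.

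\begin{lemma}
The set $S(c)$ of walls of $c$ is finite, and panels are finite.
\end{lemma}

\begin{proof}
For all but finitely many $C\in c$, Lemma~\ref{lem:distant} gives $E\supset Z\setminus C$ with a twin in $c$. By (C1), a chamber opposite to $c$ on $\bC$ is also opposite on $\bE$, so $C$ is not a wall.

For a wall $C$ with swap $r$, the members of $c$ with class $\preceq\bC$ form the finite set $c\setminus rc$. Its size is bounded independently of $c$ and $C$, by transitivity. So panels have bounded diameter.
\end{proof}

\begin{lemma}\label{lem:connected}
Two chambers which agree outside a closed set $\cL$ are joined by a sequence of crossings of walls whose classes lie in $\cL$.
\end{lemma}

\begin{proof}
Such crossings define a graph on the chambers having the given part outside $\cL$. Suppose it is disconnected, and take a closest pair $c,c'$ in different components $O,O'$. Let $r$ swap $C\in c$ with $C'\in c'$. It acts on the graph by Lemma~\ref{lem:common}. Since $d(c,rc')<d(c,c')$, it exchanges $O$ and $O'$.

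So $r$ fixes no chamber of $O$, and no chamber of $O$ has $C$ or $C'$ as a wall. The first fact shows that each chamber of $O$ contains $C$ or $C'$. The second then shows that all contain $C$.

As $C$ is not a wall of $c$, there is also a swap $s$ of $D\in c$ with $D'\in c'$, where $\bD\ne\bC$. The group $N=\langle rs\rangle$ preserves $O$, so every chamber of $Nc$ contains both $C$ and $D$. If $rs$ had north--south dynamics, $c$ would contain arbitrarily small translates of $C$. Hence $Nc$ is finite. As $rNc=sNc$, the functions $\sum_{e\in Nc}b_{e,re}$ and $\sum_{e\in Nc}b_{e,se}$ are equal. By Lemma~\ref{lem:basic}(3), they are negative exactly on $C$ and on $D$ respectively. This is a contradiction.
\end{proof}

If two walls $C,D$ of $c$ have facing classes, then $C\cup D=Z$. Indeed, otherwise (C1) would show that crossing one of them changes the other. We now treat oblique walls $C$ and $D$ of $c$, with swaps $r$ and $s$. For $k\in\mathbb Z$ put $t_k=(sr)^kr$, let $\bE_k$ be the class swapped by $t_k$, and define $c_0=c$ and $c_k=t_kc_{k-1}$. Then $c_k$ has walls in $\bE_k$ and $\bE_{k+1}$, and $t_k\bE_l=\bE_{2k-l}$.

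\begin{lemma}\label{lem:oblique}
In this situation:
\begin{enumerate}
\item there is $m\ge3$ such that $\bE_k=\bE_l$ exactly when $k\equiv l\pmod m$, and no two of these classes are nested;
\item a chamber which is opposite to $c$ on some $\bE_k$ is opposite to $c$ on $\bC$ or on $\bD$; and
\item the half-space $rD$, and hence $m$, does not depend on the choice of swaps.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The group $\langle r,s\rangle$ has finite orbits on $\cC$. So the family $\{\bE_k\}$ is finite, and no two of its classes face each other. If $\bE_k\prec\bE_l$, then Lemma~\ref{lem:nested} gives $\bE_{k\pm1}\prec\bE_l$, and inductively $\bE_l\prec\bE_l$. So no two are nested, and crossing a wall in one class of the family changes no other.

Let $m>0$ be least such that $\bE_k=\bE_{k+m}$ for some $k$. Then $m\ge3$ by obliqueness. Both $c_k$ and $c_{k+m-1}$ have a wall in $\bE_k$, and within the family they are opposite exactly on $\bE_{k+1},\dots,\bE_{k+m-1}$. Thus $t_k$ permutes these classes. By minimality $\bE_{k-1}=\bE_{k+m-1}$, and applying powers of $sr$ gives (1).

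(2) For $1\le k\le m$, let $E_k$ be the member of $\bE_k$ not in $c$. Then $E_1=sD$, $E_m=rC$, and $rE_k=E_{m-k}$ for $k<m$. For $m/2<k<m$, the chamber $c_{m-k}$ contains $C$ and $E_{m-k}$ but not $E_k$. By (C3), $E_k$ does not lean to $C$, so $E_{m-k}$ does.

Let $e$ be a chamber containing neither $E_1$ nor $E_m$. If $E_k\in e$ with $k>m/2$, then $E_{m-k}\in e$ by (C3). Symmetrically, if $E_k\in e$ with $k\le m/2$, then $E_{m+2-k}\in e$. Either step decreases $\min(k-1,m-k)$. Hence $e$ contains no $E_k$.

(3) Let $r'$ be another swap of $\bC$. The chambers $c$ and $c_{m-1}$ have a wall in $\bC$ and are opposite on $\bD$, so they are opposite on $r'\bD$. Thus $r'\bD\preceq\bE_k$ for some $k$. As $r'\bD$ is oblique to $\bC$, Lemma~\ref{lem:nested} gives $r'\bD=\bE_k$. Crossing the wall $r'D$ of $r'c$ produces a chamber which, within the family, is opposite to $rc$ only on $r'\bD$. By (2) for $rc$, we get $r'\bD=r\bD$. Since $rc$ and $r'c$ agree on this class, $r'D=rD$.
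\end{proof}

\subsection{Labelings}\label{sec:labels}

Give $S(c)$ the following structure. Each wall has a number $q$, the size of its class. Each pair of walls has a number $m$, which is $\infty$ if they face each other, is given by Lemma~\ref{lem:oblique} if they are oblique, and is $2$ otherwise. Nesting gives a partial order $\prec$.

By transitivity, all $S(c)$ are isomorphic to one structure $(S,q,m,\prec)$. Let $F$ be its finite automorphism group, and let $\Delta$ be the Dyer group of $(S,q,m)$. With $m_{ii}=1$, put
\[
L_i=\{j:j\prec i\},\qquad \St(i)=\{k:m_{ik}<\infty,\ k\not\prec i\}.
\]
No two elements of $L_i$ face each other. By Lemma~\ref{lem:nested},
\begin{equation}\label{eq:poset}
\text{if $j\prec i$ and $k\in\St(i)$, then $k\in\St(j)$ and $m_{jk}=2$.}
\end{equation}

Let $e$ and $e'$ lie in a panel of class $\bC$, with walls $C,C'\in\bC$. There is a canonical \emph{transport} from $\St(C)\subset S(e)$ to $\St(C')\subset S(e')$. If $C=C'$, then $e$ and $e'$ are joined by crossings of walls nested in $C$, by Lemma~\ref{lem:connected}. These swaps preserve each member of $\St(C)$, by Lemma~\ref{lem:nested}, and the transport is the identity. If $C\ne C'$, the transport is given by any swap of $C$ and $C'$. It is well defined by Lemma~\ref{lem:oblique}(3). Transports within a panel compose to transports.

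\begin{definition}
A \emph{labeling} is a family of isomorphisms $\ell_c:S(c)\to S$ which is preserved by all transports.
\end{definition}

\begin{lemma}\label{lem:labeling}
Labelings exist.
\end{lemma}

\begin{proof}
By compactness it suffices to label a finite set $A\subset\Omega$. For a swap $r$ of $C$ and $C'$, define the fold $\phi$ by $\phi(e)=re$ if $C'\in e$, and $\phi(e)=e$ otherwise. We claim that a labeling of $\phi(A)$ pulls back to one of $A$.

Let $e,e'$ share a panel. By Lemma~\ref{lem:basic}(2), $\phi$ agrees on both with the identity or with $r$, unless, say, $C'\in e$ and $C\in e'$. In that case $\bC$ equals or is nested in the class of the panel. By Lemma~\ref{lem:common}, $re$ lies in the same panel, and $r$ induces the transport from $e$ to $re$. If instead $C'\in e$ and $e'$ contains neither twin, then $r$ preserves each transported wall of $e'$, so pulling back at $e'$ by $r$ or by the identity gives the same labels there. This proves the claim.

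Fix a chamber $c$. If $e\in A$ differs from $c$, fold a class on which they are opposite towards $c$. Every chamber which moves gets closer to $c$. So finitely many folds take $A$ to $\{c\}$.
\end{proof}

\subsection{The action of the Dyer group}\label{sec:action}

Fix a labeling. Write $C_i(c)$ for the wall of $c$ labeled $i$, and $C_J(c)=(C_j(c))_{j\in J}$. A set $T\subset S$ is \emph{lower} if $L_i\subset T$ for all $i\in T$. A \emph{$T$-residue} is then an equivalence class of chambers under crossing walls with labels in $T$.

\begin{lemma}\label{lem:tits}
Suppose $\Delta_T$ acts on $\Omega$ on the right so that, for $i\in T$, the chambers $ca_i^n$ with $0\le n<q_i$ lie in the $i$-panel of $c$ and contain distinct twins. If $i$ is a descent of $w\in\Delta_T$, then $C_i(cw)\notin c$. In particular the action is free.
\end{lemma}

\begin{proof}
It suffices to show that if $i$ is not a descent of $w$, then $c$ and $cw$ are not opposite on the class of $C_i(cw)$. We induct on $|w|$. Take a descent $j$, and write $w=w'v$ with $w'$ shortest in $w\Delta_{\{i,j\}}$. Put $C=C_i(cw')$ and $D=C_j(cw')$. By induction, $c$ contains no twin of $C$ or of $D$.

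If $m_{ij}=2$ and $i\not\prec j$, then $C_i(cw)=C$. If $i\prec j$, then the class of $C_i(cw)$ is nested in a twin of $D$, and (C2) applies. If $m_{ij}=\infty$, then the walls labeled $i$ and $j$ of any chamber cover $Z$. By induction on $|v|$, each twin of $C_i(cw)$ lies in a twin of $C$ or of $D$, and (C2) again applies. In the oblique case the result is Lemma~\ref{lem:oblique}(2).
\end{proof}

By a \emph{component} of a subset of $S$ we mean a component of the graph joining $j$ to $k$ when $m_{jk}\ge3$. A \emph{block} is a component, with at least two elements, of some $L_i$. By~\eqref{eq:poset}, its elements are pairwise incomparable. For a block $J$, a \emph{cluster} is an equivalence class of tuples $C_J(c)$ under applying a swap of one of the entries. A \emph{framing} consists of a labeling, a numbering by $\mathbb Z/q$ of each class of size $q$, and an origin in each cluster.

\begin{prop}\label{prop:action}
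Clusters are finite. A framing determines, naturally with respect to $G$, a simply transitive right action of $\Delta$ on $\Omega$. For lower $T$, the orbits of $\Delta_T$ are the $T$-residues.
\end{prop}

\begin{proof}
We construct the action on larger and larger lower sets, adding one label $i$ at a time. By Lemma~\ref{lem:connected}, the chambers of an $i$-panel containing a given twin form an $L_i$-residue. It is finite, so $\Delta_{L_i}$ is finite by Lemma~\ref{lem:tits}.

Let $J$ be a component of $L_i$. If $J$ is a block and $j\in J$, then $C_J(ca_j)$ is obtained from $C_J(c)$ by swapping the $j$th entry. So $\Delta_J$ acts transitively on each cluster, and freely by Lemma~\ref{lem:tits}. Let $\lambda_J(c)\in\Delta_J$ carry the origin to $C_J(c)$. If $J=\{j\}$, put $\lambda_J(c)=a_j^n$, where $n$ is the number of $C_j(c)$. We define $ca_i$ by the following rule.
\begin{itemize}
\item[$(*)$] The chamber $ca_i$ lies in the $i$-panel of $c$, the number of $C_i(ca_i)$ is one more than that of $C_i(c)$, and $\lambda_J(ca_i)=\lambda_J(c)$ for each component $J$ of $L_i$.
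\end{itemize}

We need one observation. Let $L$ be a lower set on which all $m$ are finite, let $J$ be a component of $L$, and let $k\in L$. Suppose $\lambda_J$ and $a_k$ have been defined. Then $\lambda_J(ca_k)$ equals $\lambda_J(c)a_k$ if $k\in J$, and $\lambda_J(c)$ otherwise. Indeed, if $k\notin J$, then by~\eqref{eq:poset} either $J$ is a component of $L_k$ and $(*)$ applies, or $J\subset\St(k)$ and $C_J(ca_k)=C_J(c)$.

Taking $L=L_i$, we see that the $\lambda_J$ map each $L_i$-residue equivariantly, hence bijectively, to $\Delta_{L_i}=\prod_J\Delta_J$. So $(*)$ determines a unique chamber. Moreover $a_i^{q_i}$ acts trivially, and $a_i$ commutes with $a_j$ for $j\prec i$.

It remains to check the relation between $a_i$ and an earlier $a_j$, where $i$ and $j$ are incomparable and $m=m_{ij}<\infty$. Put $L=L_i\cup L_j$. By~\eqref{eq:poset}, all $m$ are finite on $L\cup\{i,j\}$, and each component of $L$ is a component of this set and of $L_i$ or $L_j$. By the observation, the corresponding $\lambda_J$ separate the chambers of an $L$-residue and are preserved by $a_i$ and $a_j$. So it suffices to check the relation on $L$-residues.

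By Lemmas~\ref{lem:nested} and~\ref{lem:connected}, the $L$-residue of $c$ consists of the chambers agreeing with $c$ outside the classes nested in $C=C_i(c)$ or $D=C_j(c)$. A swap of $C$ or $D$ therefore carries this residue to an $L$-residue, and $a_i$ and $a_j$ act on $L$-residues as the corresponding swaps $r$ and $s$ do. In the oblique case, $(sr)^m=t_mt_0$ is a product of two swaps of $\bC$, so it preserves the residue of $c$. If $m=2$, then $rsc$ and $src$ are the images of $sc$ under $r$ and $srs$. These are swaps of the same pair, so the two chambers lie in one residue.

Crossing the wall $C_i(c)$ leads into some $ca_i^n\Delta_{L_i}$, so orbits are residues. The action of $\Delta$ is transitive by Lemma~\ref{lem:connected}, and free by Lemma~\ref{lem:tits}.
\end{proof}

\section{Periodic labelings}\label{sec:periodic}

Let $\Lambda$ be a uniform lattice of $G_0$. We find a labeling with finite $\Lambda$-orbit, by an induction over residues which is set up in Section~\ref{sec:connections} and carried out in Section~\ref{sec:induction}.

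\subsection{Stable residues and connections}\label{sec:connections}

Fix a reference framing, and call its labels \emph{types}. The group $\Lambda$ acts geometrically on the graph joining chambers which share a panel. By Proposition~\ref{prop:action}, this graph is quasi-isometric to the Cayley graph of $\Delta$, so residues are quasiconvex. Hence a subgroup of $\Lambda$ acting on a residue with finitely many orbits is quasiconvex.

Let $F_i\le F$ be the pointwise stabilizer of $\St(i)$. If $i\in\St(k)$, then $F_k$ fixes $i$ and so normalizes $F_i$. Given a labeling $\ell$ and a function $\alpha:\Omega\to F$, the family $\alpha\ell$ is a labeling exactly when $\alpha F_i$ is constant on each panel which $\ell$ labels $i$.

A lower set $T$, or a $T$-residue, is \emph{stable} if $F_iT=T$ for all $i\in T$. Let $R$ be a stable $T$-residue. For $i\in T$ put $T_i=\{k\in T:i\in\St(k)\}$. This set is lower by~\eqref{eq:poset}, and is stable. An \emph{e-wall} $E$ of type $i$ in $R$ is the set of $i$-panels in a $T_i$-residue $R_E\subset R$. It is \emph{central} if $T_i=T$, in which case $i$ is maximal in $T$.

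If $\alpha$ compares another labeling with the reference one, then $\alpha(c)T$ is constant on $R$, and $\alpha(c)i$ is constant on $R_E$. So stable residues and their e-walls do not depend on the labeling, and $G$ permutes them.

A \emph{labeling of $R$} is a family $(\ell_c)_{c\in R}$ preserved by the transports in panels with types in $T$. A \emph{connection} on $R$ consists of a set of \emph{marked} panels, together with an $F$-orbit of labelings of each marked panel. We require the marked panels to form a union of e-walls, and any panel contained in a marked panel to be marked. A labeling of $R$ is \emph{parallel} if it restricts to the given orbit on each marked panel. If $\ell$ is parallel, then a labeling $\alpha\ell$ is parallel exactly when $\alpha$ is constant on marked panels.

\subsection{The induction}\label{sec:induction}

\begin{prop}\label{prop:periodic}
Let $H\le\Lambda$ act with finitely many orbits on a stable $T$-residue $R$, preserving a connection which has a parallel labeling. Then some parallel labeling has finite $H$-orbit.
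\end{prop}

\begin{proof}
We induct on $|T|$, and freely replace $H$ by finite-index subgroups. Each chamber lies in finitely many residues and e-walls, so their stabilizers in $H$ are quasiconvex whenever $H$ permutes them. Thus Lemma~\ref{lem:sep} applies.

\subsubsection*{Step 1: marking all e-walls which are not central}
By Lemma~\ref{lem:sep}(2), we may assume that distinct e-walls in one $H$-orbit share no chamber. Call these orbits \emph{colors}. We treat the unmarked, non-central colors one at a time, in order of increasing $|L_i|$. When a color is reached, all panels properly contained in its panels are already marked.

For each $E$ of this color, the inductive hypothesis gives a parallel labeling $\tau_E$ of $R_E$ with finite orbit under the stabilizer of $E$. By Lemma~\ref{lem:sep}(1), we may choose the $\tau_E$ equivariantly under a finite-index subgroup. Mark the panels of $E$, using the restrictions of $\tau_E$. We must show that the enlarged connection has a parallel labeling.

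Each panel imposes an equivalence relation on its labeled chambers, and the relation of a smaller panel implies that of a larger one. Identify $R$ with $\Delta_T$, and label the chambers $w$ in order of length. It suffices that, for each descent $i$, the chamber $w$ is related to the shortest element $w_i$ of $w\langle a_i\rangle$.

Let $I$ be the set of $\prec$-minimal descents of $w$. We need only consider these. For if $j\prec i$ are both descents, then $w$, $w_j$, $(w_j)_i=(w_i)_j$ and $w_i$ lie in one $i$-panel, and the condition for $j$ implies that for $i$.

We have $I\subset T_i$ for each $i\in I$. So the $i$-panels meeting $w\Delta_I$ belong to a single e-wall, which passes through $w$. At most one of these e-walls has the current color. Hence there is a family $\tau$ on $w\Delta_I$ satisfying the conditions of all panels with types in $I$: take $\tau_E$ if some $E$ among them has the current color, and an old parallel labeling otherwise.

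Write the labels already chosen on $w\Delta_I$ as $\alpha\tau$, having multiplied $\tau$ by a constant so that $\alpha=1$ at the shortest chamber. The $i$-panels have a constant $\tau$-label $\tau(i)$. Put $N_i=1$ if they are marked, and $N_i=F_{\tau(i)}$ otherwise. These groups normalize one another, and $\alpha$ takes values in their product. Lemma~\ref{lem:triangular} extends $\alpha$ from the chambers shorter than $w$ to $w$, as required.

\subsubsection*{Step 2: the central e-walls}
Now only central e-walls are unmarked. There are finitely many, and we may assume $H$ preserves each. Then $H$ permutes the $(T\setminus I)$-residues in $R$ for every set $I$ of central types.

Let $\ell$ be parallel. If $i$ is the type of an unmarked e-wall, let $N_i=F_{\ell(i)}$, where $\ell(i)$ is its constant $\ell$-label. Otherwise let $N_i=1$. Each $N_i$ is normal in $N=\prod N_i$. Let $\cG\le N^R$ be the group from Section~\ref{sec:dyer}, on which $H$ acts by permuting chambers. The set $\cG\ell$ consists of parallel labelings. Write $h\ell=\alpha_h\ell$ for $h\in H$. The values of $\alpha_h$ normalize $N$ and lie in one coset of $N$, and this coset depends multiplicatively on $h$. So a finite-index subgroup preserves $\cG\ell$.

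Take a chief series $N=M_0>M_1>\dots>M_n=1$, and put $\cG_k=\cG\cap M_k^R$. Suppose $H$ preserves $\cG_k\ell$. It suffices to find a point with finite $H$-orbit in $\cG_{k+1}\backslash\cG_k\ell$, since after $n$ such steps we are done. This set is a torsor under $\cG_k/\cG_{k+1}\le A^R$, where $A=M_k/M_{k+1}$.

Let $\cK$ be the simplicial complex of sets $I\subset T$ with $N_I\cap M_k\not\le M_{k+1}$. Such sets consist of central types, and for them $N_I\cap M_k$ surjects onto $A$. By Lemma~\ref{lem:triangular}, $\cG_k/\cG_{k+1}$ is the group $A_\cK$ of products $\prod[b_w]_w$ with $b_w\in A$, taken over those $w$ with $I(w)\in\cK$. The same lemma shows that if $\cK$ is the full simplex on $I$, then $A_\cK=A^\cR$, where $\cR$ is the set of $(T\setminus I)$-residues in $R$.

Suppose $A$ is nonabelian, hence perfect. For $I,I'\in\cK$, the commutator of $N_I\cap M_k$ and $N_{I'}\cap M_k$ surjects onto $A$ and lies in $N_{I\cup I'}$. So $\cK$ is a simplex. The torsor is then a product, over $\cR$, of finite sets, and Lemma~\ref{lem:sep}(1) gives the required point.

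Suppose $A$ is abelian. We claim that $A_\cK$ is virtually acyclic for every complex $\cK$ on the central types. For a simplex this is Lemma~\ref{lem:sep}(3). Otherwise write $\cK=\cK_1\cup\cK_2$ with smaller subcomplexes. Uniqueness in Lemma~\ref{lem:triangular} gives an exact sequence of $H$-modules
\[
0\to A_{\cK_1\cap\cK_2}\to A_{\cK_1}\oplus A_{\cK_2}\to A_\cK\to0,
\]
and the claim follows by induction from the long exact sequence. In particular, the class of the torsor in $H^1(H;A_\cK)$ vanishes on a finite-index subgroup. That subgroup has a fixed point.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:dyer}]
Let $\Delta$ be the Dyer group from Section~\ref{sec:labels}. It depends only on $W$ and $G_0$. Let $\Lambda$ be a uniform lattice of $G_0$. By Lemma~\ref{lem:labeling} and Proposition~\ref{prop:periodic}, applied to $R=\Omega$ with no marked panels, a finite-index subgroup preserves a labeling.

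This subgroup has finitely many orbits of classes and clusters. Their stabilizers are quasiconvex, since each contains a finite intersection of hyperplane stabilizers with finite index. By Lemma~\ref{lem:sep}(1), some torsion-free subgroup $\Lambda_1$ of finite index preserves a framing. It therefore commutes with the simply transitive action of Proposition~\ref{prop:action}.

Fix $c\in\Omega$. The equation $gc=c\rho(g)$ defines a homomorphism $\rho:\Lambda_1\to\Delta$. By Lemma~\ref{lem:basic}(4), it is injective and its image has finite index.
\end{proof}

Corollary~\ref{cor:graph} follows by taking $G_0$ to be the automorphism group of the graph.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $n\ge3$ there are incommensurable cocompact arithmetic lattices acting on $\HH^n$, so no group acting geometrically on $\HH^n$ is action rigid.

Conversely, suppose $W$ and $\Lambda$ have a common model geometry. Both are uniform lattices of its isometry group, which is a non-amenable hyperbolic locally compact group. By~\cite[Proposition~5.10]{CCMT}, its quotient by a compact normal subgroup is either totally disconnected, or a virtually connected simple Lie group of rank one. In the first case Theorem~\ref{thm:dyer} applies.

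In the second case both groups act geometrically on a rank one symmetric space. The fixed set of a reflection of $W$ separates the boundary sphere, so it bounds a totally geodesic hypersurface. The symmetric space is therefore $\HH^n$. Our hypothesis forces $n=2$. Both groups are then virtually closed hyperbolic surface groups, and so are commensurable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:uniform}]
A uniform group of quasi-isometries containing the image of $W$ acts on $Z$ by uniformly quasi-M\"obius maps. Its closure $G_0$ in $\operatorname{Homeo}(Z)$ is thus locally compact, and acts properly and cocompactly on triples; see~\cite{Furman}. It has $W$ as a uniform lattice. By the preceding proof and our hypothesis, $G_0$ is totally disconnected modulo a compact normal subgroup.

In (1), each group quasi-isometric to $W$ is a uniform lattice of $G_0$, and Theorem~\ref{thm:dyer} applies. In (2), each group commensurable to $W$ is a uniform lattice of $G_0$, so it acts geometrically on a Cayley--Abels graph $X$ of $G_0$. The converse is Corollary~\ref{cor:graph}.
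\end{proof}

\section{Discussion}\label{sec:discussion}

We close by indicating where the hypotheses enter and what is not proved here.

Hyperbolicity cannot be dropped. A product of two regular trees is the Davis complex of a right-angled Coxeter group, and for suitable valences it is also a model geometry for an infinite simple group~\cite{BurgerMozes}. One-endedness enters through the connectedness and local connectedness of $Z$, which make the components of a reflection useful. We make no claim about groups with infinitely many ends.

The proof requires the reflections of $W$ to act on the model. A model geometry for a torsion-free finite-index subgroup need not admit such an action. So Theorem~\ref{thm:main} does not by itself give action rigidity for those subgroups, and in particular not for the geometric amalgams of free groups studied in~\cite{DST}.

Finally, our criterion is sufficient for commensurability, and we obtain necessity only under the hypothesis of Corollary~\ref{cor:uniform}(2). That hypothesis fails for the groups of~\cite{DST}, because powers of a Dehn twist in a finite cover do not form a uniform group. We do not determine which commensurable pairs of such groups have a common model geometry.

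\end{document}
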